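# Families of hyperelliptic Jacobians with no complex multiplication in any fibre

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $J(F)$ for the Jacobian of $y^2=F(x)$. Call a principally polarized abelian variety $J$ of dimension $g$ in characteristic zero **generic** if, for a model over a finitely generated field, the $\ell$-adic Galois image is Zariski dense in $\mathrm{GSp}_{2g}$ for every $\ell$. It suffices to check one $\ell$, by [LP, Thm. 4.3] and specialization to a number field [N].

A generic $J$ has geometric endomorphism ring $\mathbf Z$ and Mumford–Tate group $\mathrm{GSp}_{2g}$. It lies on no proper special subvariety of $\mathcal A_g$, and all its powers satisfy the Hodge, Tate and Mumford–Tate conjectures.

### Previous results

Zarhin proved that $\operatorname{End}J(f)=\mathbf Z$ when the Galois group of $f$ is $S_n$ or $A_n$, $n\ge5$ [Z1]. The source paper treats Mathieu and projective linear groups. He later treated $y^2=(x-t)f(x)$ and $y^2=(x-t_1)(x-t_2)f(x)$ with parameters in the ground field [Z2]. These criteria need a large Galois group, so they cannot control all parameters in $\overline{\mathbf Q}$.

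For families with generic general fibre, the best results I know about the exceptional fibres are these.

* They are sparse among points of bounded degree (Masser [M]).
* Over a curve, finitely many have bounded degree (Cadoret–Tamagawa [CT]; see also [EHKE] for the pencil $(x-t)f(x)$).
* Those with extra endomorphisms are $p$-adically nowhere dense in the good reduction locus (Maulik–Poonen [MP]).

For $g\ge3$, the Zilber–Pink conjecture predicts that a Hodge-generic curve in $\mathcal A_g$ has only finitely many exceptional points altogether. Over $\overline{\mathbf Q}$ there are partial results, for certain types of exceptional points and under degeneration hypotheses, such as those of Daw–Orr [DO]. I know of no previous example of a non-isotrivial family over $\overline{\mathbf Q}$ with no exceptional fibre. (The literature is cited from memory.)

### New results

We show that fixing about seven eighths of the branch points suitably forces the Jacobian to be generic, wherever the remaining branch points lie in $\mathbf C$.

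**Theorem 1.** *Let $d\ge0$, $g\ge4d+2$ and $n=2g+2-d$. There is a nonzero $\Delta\in\mathbf F_2[a_0,\dots,a_{n-1}]$ with the following property. Let $f=x^n+\sum a_ix^i$ have algebraic integer coefficients, and suppose $\Delta(a_0,\dots,a_{n-1})\neq0$ modulo some prime above $2$. Then the Jacobian of*
$$y^2=f(x)(x-t_1)\cdots(x-t_d)$$
*is generic for **all** $t_1,\dots,t_d\in\mathbf C$ for which the right side is squarefree.*

For example, one may take $f=\prod_{i=1}^n(x-\zeta^{N^i})$, where $N>\deg\Delta$ and $\zeta$ is any root of unity of sufficiently large odd order. This polynomial has trivial Galois group over $\mathbf Q(\zeta)$.

The case $d=1$ gives, for every $g\ge6$, curves in $\mathcal A_g$ over number fields that satisfy the full Zilber–Pink conjecture, with empty exceptional set.

Theorem 1 follows from a congruence criterion. Let $\mathbf P^{2g+2}$ be the projective space of polynomials of degree at most $2g+2$.

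**Theorem 2.** *Let $d\ge0$ and $g\ge4d+2$. There is a closed subset $Z\subset\mathbf P^{2g+2}_{\mathbf F_2}$ of codimension greater than $d$ with the following property. If $F\in\overline{\mathbf Q}_2[x]$ is squarefree of degree $2g+1$ or $2g+2$, and the reduction of the point $[F]$ is not in $Z$, then $J(F)$ is generic.*

The reduction of $F$ need not be squarefree. This is essential for Theorem 1.

**Corollary.** *For $g\ge4d+2$ there is a family of genus $g$ hyperelliptic curves over a geometrically irreducible $\mathbf Q$-variety, with $d$-dimensional image in moduli, such that every complex fibre has generic Jacobian.*

For arbitrary abelian varieties we reach the optimal dimension.

**Theorem 3.** *For every $g\ge3$, $\mathcal A_g$ contains a complete subvariety of dimension $g-2$, defined over $\overline{\mathbf Q}$, all of whose complex points are generic.*

This is sharp, since every subvariety of dimension at least $g-1$ contains non-generic points [KU]. I do not claim that the range $g\ge4d+2$ is optimal, and I have not computed $\Delta$.

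**Method.** Over $\overline{\mathbf Q}_2$, the curve $y^2=F(x)$ contains many copies of one open piece of the elliptic curve $z^2=1+s^3$. These pieces let us compute part of its crystalline period matrix in characteristic $2$. Any extra Galois-invariant tensor forces a relation of bounded degree, over a fixed finite field, among these reduced periods. Only finitely many such relations exist.

The elliptic pieces are familiar from the work of Raynaud and Lehr–Matignon on stable reduction. Stoll [St] used $2$-adic congruences to exclude unlikely intersections of another kind.

## 2. Two preliminaries

The *degree* of a projective algebraic set means the sum of the degrees of its components. Grassmannians carry their Plücker embeddings. We use two standard facts.

**(R1)** The reduction $\overline Y$ of a closed set $Y\subset\mathbf P^M_{\overline{\mathbf Q}_p}$ is closed, with dimension and degree at most those of $Y$. Suppose $Y$ is stable under an element of $\operatorname{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ inducing $x\mapsto x^Q$ on the residue field. Then $\overline Y$ is defined over $\mathbf F_Q$. Linear subspaces reduce to linear subspaces of the same dimension.

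**(R2)** Over a given finite field, $\mathbf P^M$ has only finitely many closed subsets of bounded degree.

Let $H$ be a symplectic space of dimension $2g\ge4$ over an algebraically closed field of characteristic zero. Let $G\subset\mathrm{GSp}(H)$ be connected and reductive, with Lie algebra $\mathfrak g$. Define $X_G$ to be the set of Lagrangians that are images of idempotents in $\mathfrak g$.

**Lemma 4.**

1. *$X_G$ is closed, of degree at most a constant $B$ depending only on $g$.*
2. *If $G\ne\mathrm{GSp}(H)$, $H$ is irreducible and $[\mathfrak g,\mathfrak g]$ is simple, then $\dim X_G\le g$.*
3. *If $G\ne\mathrm{GSp}(H)$, then $\dim X_G\le g(g+1)/2-(g-1)$.*

*Proof.* (1) Every idempotent $e\in\mathfrak g$ is conjugate into a fixed Cartan subalgebra. Thus $X_G$ has at most $\binom{2g}{g}$ orbits. The parabolic subgroup defined by $e$ stabilizes $eH$, so each orbit is the closed orbit of a highest weight line in $\bigwedge^gH$. There are finitely many semisimple Lie algebras of rank at most $g$, and each has finitely many irreducible representations of dimension at most $\binom{2g}{g}$. This bounds the degrees.

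(2) We may assume $X_G\neq\emptyset$. Then $\mathfrak g$ contains the scalars, so $[\mathfrak g,\mathfrak g]\ne\mathfrak{sp}(H)$. The irreducible representations of simple Lie algebras in which a semisimple element has exactly two eigenvalues are classified in [D, §1.3] and [Se]. Apart from the standard representation of $\mathfrak{sp}_{2g}$, the symplectic cases are:

| Algebra | Representation | $g$ | Orbit dimension |
|---|---|---|---|
| $A_{2k-1}$, $k\ge3$ odd | $\bigwedge^k$ | $\frac12\binom{2k}{k}$ | $2k-1$ |
| $B_k$, $k\ge5$, $k\equiv1,2\pmod 4$ | spin | $2^{k-1}$ | $2k-1$ |
| $D_k$, $k\ge6$, $k\equiv2\pmod 4$ | half-spin | $2^{k-2}$ | $2k-2$ |

In each case the orbit dimension is at most $g$.

(3) If $G$ preserves a nondegenerate subspace of dimension $2a$, with $0<a<g$, each orbit lies in a product of two Lagrangian Grassmannians. This product has codimension $a(g-a)\ge g-1$.

If $H$ is reducible with no such subspace, it is the sum of two invariant Lagrangians. Then $eH$ is determined by its intersection with one of them, so $\dim X_G\le g^2/4$.

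If $H$ is irreducible, write $H=\bigotimes H_i$ according to the simple ideals of $\mathfrak g$. Since $e$ has only two eigenvalues, it has a nonzero component in exactly one simple ideal. If there are at least two ideals, then $\dim H_i\le g$, and again $\dim X_G\le g^2/4$. Otherwise (2) applies.

Finally, $\max(g,g^2/4)\le g(g+1)/2-(g-1)$. ∎

## 3. A statement in characteristic two

Put $m=g!$ and $k_0=\mathbf F_{4^m}$. Let $\Omega\supset k_0$ be algebraically closed. Every $F\in\Omega[x]$ of degree at most $2g+2$ is uniquely
$$F=A^2+xq^2,\qquad \deg A\le g+1,\quad\deg q\le g.$$
Call $\beta\in\Omega$ *good* if it is a simple root of $q$ and $A(\beta)\ne0$. Let $\lambda_\beta$ be the linear Taylor polynomial of $A+\sqrt\beta\,q$ at $\beta$. From $F=(A+\sqrt\beta\,q)^2+(x-\beta)q^2$ we get
$$F\equiv\lambda_\beta^2+q'(\beta)^2(x-\beta)^3\pmod{(x-\beta)^4}.\tag{1}$$

A *marking* of $F$ consists of distinct good points $\beta_1,\dots,\beta_r$ with $2r\ge g+2$, together with elements $c_a$ satisfying
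$$c_a^3=A(\beta_a)^2/q'(\beta_a)^2.$$
Write $\lambda_a=\lambda_{\beta_a}$, $q_0=\prod_a(x-\beta_a)$ and $q=q_0q_1$.

Let $R=(\Omega[s]/s^2)^r$. Denote the elements $1,s$ of the $a$-th factor by $e_a,n_a$. This basis identifies $R$ with $\Omega^{2r}$. A vector or tensor is *constant* if its coordinates lie in $k_0$. Define
$$\pi:\Omega[x]\to R,\qquad \pi(h)=\left(\frac{c_a\,h(\beta_a+c_as)}{\lambda_a(\beta_a+c_as)}\right)_a,\qquad P=\{\pi(h):\deg h<g\}.$$
The map $\pi$ is onto, with kernel $(q_0^2)$. A nonzero polynomial of degree less than $g$ has fewer than $2r-2$ zeros, counted with multiplicity. Hence
$$\dim P=g,\qquad P\cap\langle e_a,n_a\rangle=0,\qquad P\cap\langle n_a,n_b\rangle=0.\tag{2}$$

Call the marking *rigid* if both of the following hold.

* **(A)** The constant tensors in $P\otimes R+R\otimes P$ form a $k_0$-space of dimension at most $1$.
* **(B)** $P$ lies on no closed subset of $\mathrm{Gr}(g,2r)$ defined over $k_0$ with dimension at most $g$ and degree at most $B$.

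**Proposition 5.** *Let $g\ge4d+2$. If the coefficients of $F$ generate a field of transcendence degree at least $2g+3-d$ over $k_0$, then $F$ has a rigid marking.*

*Proof.* The coefficients of $q$ have transcendence degree at least $g+1-d$. So $q\ne0$, and its roots have transcendence degree at least $g-d$.

**Step 1: choosing a marking with many derivations.** Suppose $q$ has $r_0$ good roots $\beta_a$, another $j_1$ simple roots, and $j_2$ distinct multiple roots. The $j_1$ simple roots that are not good are roots of $A$. Write $A=A_0A_1$, where $A_0$ is the monic polynomial with exactly these roots. Consider the following elements:

* the leading coefficient of $q$ and its $j_1+j_2$ roots that are not good;
* the $r_0$ elements $\sqrt{\beta_a}$;
* the $g+2-j_1$ coefficients of $A_1$.

These $g+3+r_0+j_2$ elements generate a field over $k_0$ containing the coefficients of $F$. Its transcendence degree therefore falls short of the number of generators by at most
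$$\epsilon=r_0+j_2+d-g\ge0.$$
Since $r_0+j_1+2j_2\le g$, we have
$$\epsilon+j_1+j_2\le d.\tag{3}$$
Adjoin cube roots $c_a$, which is a separable extension, and call the resulting field $K$.

Let $\mathcal D$ be the $K$-space of derivations of $K/k_0$ that kill the generators of the first kind. They kill each $\beta_a$, since it is a square in $K$, and hence they kill the coefficients of $q$. They also kill $c_a$, since $c_a^3$ is a nonzero square.

The tuples $((\delta\sqrt{\beta_a})_a,\delta A_1)$, for $\delta\in\mathcal D$, form a subspace of codimension at most $\epsilon$ in the space of all such tuples. Moreover
$$\delta\lambda_a\equiv A_0\,\delta A_1+(\delta\sqrt{\beta_a})\,q\pmod{(x-\beta_a)^2}.$$
On the space of all tuples, this formula gives a surjection onto $\prod_aK[x]/(x-\beta_a)^2$. Indeed, $\delta A_1$ can prescribe the values at the $\beta_a$, because $r_0\le g-j_1$, and then $\delta\sqrt{\beta_a}$ can prescribe the derivatives. So the image of $\mathcal D$ has codimension at most $\epsilon$.

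If a nonzero linear form vanishes on this image, discard a factor on which the form is nonzero. This lowers the codimension. After at most $\epsilon$ deletions, $\mathcal D$ surjects onto the remaining factors. Their number satisfies
$$r\ge r_0-\epsilon=g-d-j_2\ge g-2d.$$
Thus $2r\ge g+2$, and they give a marking. By (3),
$$g-r\le2d,\qquad q_1\text{ has at most }d\text{ distinct roots}.\tag{4}$$

From now on take $R$ and $P$ over $K$, with $\delta$ acting on coordinates. Put $\mu_\delta=((\delta\lambda_a/\lambda_a)(\beta_a+c_as))_a$. Then $(\delta+\mu_\delta)\pi(h)=\pi(\delta h)$, so
$$(\delta+\mu_\delta)P\subset P,\qquad\text{and }\delta\mapsto\mu_\delta\text{ maps }\mathcal D\text{ onto }R.\tag{5}$$

**Step 2: proof of (B).** We first show that $\mu P\subset P$, for $\mu\in R$, forces $\mu$ to be a scalar. Write $\mu\pi(1)=\pi(h)$ with $\deg h<g$. If $i=\deg h\ge1$, then $\mu\pi(x^{g-i})=\pi(hx^{g-i})\notin P$, because $\pi$ is injective in degrees below $2r$. So $h$ is constant and $\mu$ is a scalar.

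Let $K_0\subset K$ be the field of definition of $P$ over $k_0$. If $\delta\in\mathcal D$ kills $K_0$, then $\delta P\subset P$, so $\mu_\delta$ is a scalar. By (5), the restriction map $\mathcal D\to\operatorname{Der}_{k_0}(K_0,K)$ has rank at least $2r-1$. Since $k_0$ is perfect, $\operatorname{trdeg}K_0\ge2r-1>g$. This proves (B).

**Step 3: every constant vector in $P+Kn_a$ is a multiple of $n_a$.** Let $p=p_0+\tau n_a\in P$ with $p_0$ constant, and let $b\ne a$. Choose $\delta$ with $\mu_\delta=n_b$. Then
$$(\delta\tau)n_a+n_bp\in P\cap\langle n_a,n_b\rangle=0.$$
Thus $n_bp=0$, which means $e_bp\in Kn_b$. Now choose $\mu_\delta=e_b$. The same argument gives $e_bp=0$. So $p\in\langle e_a,n_a\rangle$, and $p=0$ by (2).

**Step 4: the shape of a constant tensor.** Let $T\in P\otimes R+R\otimes P$ be constant. By (5), for every $\mu\in R$,
$$(\mu\otimes1+1\otimes\mu)T\quad\text{vanishes in }(R/P)\otimes(R/P).\tag{6}$$
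For $\mu=n_a$ this tensor is $n_a\otimes v+v'\otimes n_a$ with $v,v'$ constant. Since $n_a\notin P$, both $v$ and $v'$ lie in $P+Kn_a$. By Step 3 they are multiples of $n_a$, and (6) makes them equal. Therefore
$$T=\sum_at_a(e_a\otimes n_a+n_a\otimes e_a)+\sum_{a,b}t_{ab}\,n_a\otimes n_b,\qquad t_a,t_{ab}\in k_0.$$

Taking $\mu=e_a$ in (6) gives $\sum_bt_{ab}n_b\in P+Kn_a$. So $t_{ab}=0$ for $a\ne b$, by Step 3.

For every linear form $\xi$ vanishing on $P$ we now have
$$0=(\xi\otimes\xi)(T)=\xi\Big(\sum_a\sqrt{t_{aa}}\,n_a\Big)^2.$$
Thus the constant vector $\sum\sqrt{t_{aa}}\,n_a$ lies in $P$. It is zero by Step 3 and (2). To prove (A), it remains to show that the $t_a$ are all equal.

**Step 5: the $t_a$ are equal.** For a polynomial $w$ of degree at most $2r-g-1$, define a linear form on $R$ by
$$\xi_w(\pi(h))=\sum_a\operatorname{Res}_{\beta_a}\frac{hw\,dx}{q_0^2}.$$
It vanishes on $P$ by the residue theorem.

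The $a$-th components of $\pi(1)$ and $\pi(x-\beta_a)$ form a basis of $\langle e_a,n_a\rangle$, with determinant $c_a^3/A(\beta_a)^2=q'(\beta_a)^{-2}$. On this basis $\xi_w$ takes the values $w'(\beta_a)/q_0'(\beta_a)^2$ and $w(\beta_a)/q_0'(\beta_a)^2$. Hence
$$0=(\xi_w\otimes\xi_{\tilde w})(T)=\sum_at_a\frac{q_1(\beta_a)^2}{q_0'(\beta_a)^2}\,(w\tilde w)'(\beta_a).$$
Take $w=x^i$ and $\tilde w=x^{i+1}$, and extract square roots:
$$\sum_a\frac{\sqrt{t_a}\,q_1(\beta_a)}{q_0'(\beta_a)}\,\beta_a^i=0\qquad(0\le i\le2r-g-2).$$
Let $q_2$ be the polynomial of degree less than $r$ with $q_2(\beta_a)=\sqrt{t_a}\,q_1(\beta_a)$. By partial fractions, these equations say that $q_2/q_0=O(x^{g-2r})$ at infinity. So $\deg q_2\le g-r\le2d$.

Suppose the $t_a$ are not all equal. Then $q_2/q_1$ is nonconstant, and each $\beta_a$ is a root of the nonzero polynomial $q_2-\sqrt{t_a}\,q_1$. All roots of $q$ are therefore algebraic over the field generated by the roots of $q_1$ and the coefficients of $q_2/\kappa$, where $\kappa$ is the leading coefficient of $q_1$. By (4),
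$$g-d\le d+(2d+1),$$
contrary to $g\ge4d+2$. ∎

**Definition of $Z$.** By (R2), conditions (A) and (B) involve only finitely many tensors and subvarieties. By Chevalley's theorem, the polynomials with no rigid marking therefore form a constructible set, defined over $k_0$ independently of $\Omega$. It is a cone, because scaling $F$ does not change $P$. Proposition 5, applied to the generic points of its closure, shows that this closure has codimension greater than $d$.

Let $Z\subset\mathbf P^{2g+2}_{\mathbf F_2}$ be the union of the Galois conjugates of the projectivized closure. Every point outside $Z$ has a rigid marking.

## 4. Periods at the prime 2

Let $\mathcal O$ be the valuation ring of $\overline{\mathbf Q}_2$. We use the following standard facts. Let $C$ be a smooth projective curve with a semistable model over a finite extension $L/\mathbf Q_2$, and let $L_0$ be the maximal unramified subfield of $L$. Fix a branch of the logarithm.

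**(H1)** The space $D=D_{\rm st}(H^1_{\text{ét}}(C_{\overline L},\mathbf Q_2))$ is the Hyodo–Kato cohomology of the model, and $D\otimes_{L_0}L=H^1_{\rm dR}(C/L)$, compatibly with filtrations and cup products [HK, T]. Its Frobenius $\varphi$ is semilinear over the Frobenius $\sigma$ of $L_0$, and $\langle\varphi u,\varphi v\rangle=2\sigma\langle u,v\rangle$.

**(H2)** Let $S$ be a nonempty smooth affine open subset of the special fibre. Restriction of de Rham classes to strict neighbourhoods of the tube of $S$ is the scalar extension of a Frobenius-equivariant map $D\to H^1_{\rm rig}(S/L_0)$ [CI, GK]. If the model is smooth, this map is injective.

Fix $\gamma\in\operatorname{Gal}(\overline{\mathbf Q}_2/\mathbf Q_2(2^{1/3}))$ inducing $x\mapsto x^4$ on the residue field. On $H=H^1_{\rm dR}(C/\overline{\mathbf Q}_2)$ define the $\gamma$-semilinear bijection
$$\Phi=-\tfrac12\,\varphi^2\otimes\gamma.$$
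It satisfies $\langle\Phi u,\Phi v\rangle=\gamma\langle u,v\rangle$. Let $\gamma$ act coordinatewise on $\overline{\mathbf Q}_2^{\,2r}$.

**Proposition 6.** *Let $C$ be the curve $y^2=F(x)$, where $F\in\mathcal O[x]$ is squarefree of degree $2g+1$ or $2g+2$. Fix a marking of $\overline F$. There is a linear map $\Pi:H\to\overline{\mathbf Q}_2^{\,2r}$ such that:*

1. *$\Pi\Phi=\gamma\Pi$;*
2. *for $h\in\mathcal O[x]$ of degree less than $g$, the vector $\Pi(h\,dx/y)$ is integral and reduces to $\pi(\overline h)$.*

*Proof.* We construct the two coordinates belonging to one marked point $(\beta,c)$, enlarging $L$ as needed.

*An elliptic piece of $C$.* The polynomial $F'^2-2FF''$ reduces to $q^4$, so it has a root $b\in\mathcal O$ lifting $\beta$. Put
$$l_0=\sqrt{F(b)},\qquad l_1=\frac{F'(b)}{2l_0},\qquad l=l_0+l_1(x-b).$$
Here $l_0$ is a unit and $l_1^2=F''(b)/2\in\mathcal O$. Thus $l\in\mathcal O[x]$, and
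$$F=l^2+(x-b)^3M(x),\qquad M\in\mathcal O[x].$$
Comparison with (1) gives $\overline l=\lambda_\beta$ and $\overline M(\beta)=q'(\beta)^2\ne0$. Hence
$$s=(x-b)(M/l^2)^{1/3}$$
is a coordinate of $\mathcal O_L[[x-b]]$. We choose the cube root so that $dx/ds$ at $s=0$ reduces to $c$.

With $z=y/l$, the part of $C$ over the disc $|x-b|<1$ is identified with the open subset $U=\{|s|<1\}$ of the elliptic curve
$$E:\ z^2=1+s^3.$$

*Restricting classes to $U$.* On the affine curve, every class $\eta\in H$ is represented by $h\,dx/y$ for some polynomial $h$. After scaling we may take $h$ integral. On $U$,
$$h\,\frac{dx}{y}=w(s)\frac{ds}{z},\qquad w=\frac{h}{l}\,\frac{dx}{ds}\in\mathcal O_L[[s]].$$
For $v\in\mathcal O_L[[s]]$ we have
$$d(2vz)=\big(3s^2v+2(1+s^3)v'\big)\frac{ds}{z}.$$
By successive approximation modulo powers of $2$, we can write
$$w=p_0+p_1s+3s^2v+2(1+s^3)v',$$
where $p_0,p_1\in\mathcal O_L$ and $p_0+p_1s\equiv w\pmod{(2,s^2)}$. Thus $\eta$ has the same restriction to $U$ as
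$$\eta_E=(p_0+p_1s)\,ds/z\in H^1_{\rm dR}(E).$$
We take $(p_0,p_1)$ as the two coordinates of $\Pi(\eta)$. The reduction of $dx/ds$ is congruent to $c$ modulo $s^2$, which gives assertion 2.

*Frobenius.* The substitution $z=1+2Y$, $s=2^{2/3}X$ turns $E$ into $Y^2+Y=X^3$. This curve is smooth over $\mathbf Z_2$ and has three points over $\mathbf F_2$, so $\varphi^2=-2$. Thus $\Phi$ fixes the $\mathbf Q_2$-rational de Rham classes of this model. Since $\gamma$ fixes $2^{1/3}$, it follows that $\Phi$ fixes the basis $ds/z,\ s\,ds/z$.

The affinoid $|X|\le1$ lies in $U$, and its reduction is a smooth affine curve of genus one. Since its genus is positive, it gives a component of any semistable reduction of $C$. A sufficiently small affine open subset $S$ of this component has the same tube in $C$ and in $E$, and $U$ is a neighbourhood of that tube in both curves.

So $\eta$ and $\eta_E$ have the same image in $H^1_{\rm rig}(S)\otimes\overline{\mathbf Q}_2$. By (H2), both restriction maps commute with $\Phi$, and the one from $E$ is injective. Hence $\eta\mapsto\eta_E$ is well defined, linear, and commutes with $\Phi$. This gives assertion 1. ∎

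## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 2

Scale $F$ to be integral with nonzero reduction, and choose a rigid marking of $\overline F$. Keep the notation of §4. Let $\Lambda=H^0(C,\Omega^1)\subset H$ be the Hodge subspace.

Choose a finitely generated field of definition in $\overline{\mathbf Q}_2$, large enough that the Zariski closure $G_0$ of the $2$-adic Galois image is connected. It is reductive by Faltings [F]. Take $L$ to contain this field.

Then $D_{\rm st}(-)\otimes\overline{\mathbf Q}_2$ is a fibre functor on representations of $G_0$. Its automorphism group $G\subset\mathrm{GSp}(H)$ is isomorphic to $(G_0)_{\overline{\mathbf Q}_2}$. We must prove $G=\mathrm{GSp}(H)$.

Since $\mathfrak g=D_{\rm st}(\operatorname{Lie}G_0)\otimes\overline{\mathbf Q}_2$, we have $\Phi\mathfrak g\Phi^{-1}=\mathfrak g$. The Hodge filtration is an exact tensor filtration, so a cocharacter of $G$ splits it [SR, IV.2.4]. Thus there is an idempotent $e\in\mathfrak g$ with image $\Lambda$.

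For $i\in\mathbf Z$ put
$$\Lambda_i=\Phi^{mi}\Lambda,\qquad P_i=\Pi\Lambda_i=\gamma^{mi}P_0.$$
Each $\Lambda_i$ is Lagrangian. By Proposition 6, $\Pi$ is injective on each $\Lambda_i$, and $P_0$ reduces to $P$.

**Step 1: $\bigcap_iP_i=0$.** This intersection is $\gamma^m$-stable. If it were nonzero, (R1) would give a nonzero constant vector $p\in P$. The tensors $p\otimes p'$, with $p'$ any constant vector, would contradict (A).

**Step 2: only scalars preserve all the $\Lambda_i$.** Let
$$\mathcal E=\{u\in\operatorname{End}H:u\Lambda_i\subset\Lambda_i\text{ for all }i\}.$$
This algebra is stable under symplectic adjoints and under conjugation by $\Phi^m$.

Write $\mathcal R=\overline{\mathbf Q}_2^{\,2r}$, and define $j:\mathcal R^*\to H$ by $\langle j\xi,v\rangle=\xi(\Pi v)$. Then $\Phi j=j\gamma$ and $j(P_i^\perp)\subset\Lambda_i$. Consider the linear map
$$\mathcal E\to\operatorname{Hom}(\mathcal R^*,\mathcal R)=\mathcal R\otimes\mathcal R,\qquad u\mapsto\Pi uj.$$
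Its image is $\gamma^m$-stable. It lies in $P_0\otimes\mathcal R+\mathcal R\otimes P_0$, because $\Pi uj$ maps $P_0^\perp$ into $P_0$. By (R1) and (A), the image has dimension at most one.

It remains to show that this map is injective. Suppose $\Pi uj=0$. Then
$$uj(P_i^\perp)\subset\Lambda_i\cap\ker\Pi=0.$$
The $P_i^\perp$ span $\mathcal R^*$ by Step 1, so $uj=0$.

The adjoint $u^\dagger$ also satisfies $\Pi u^\dagger j=0$. Hence $u^\dagger j=0$, which says $\Pi u=0$. Therefore $u\Lambda\subset\Lambda\cap\ker\Pi=0$.

Finally $\Lambda+\operatorname{im}j=H$, because its orthogonal complement is $\Lambda\cap\ker\Pi=0$. So $u=0$.

**Step 3: $H$ is irreducible and $[\mathfrak g,\mathfrak g]$ is simple.** Each $\Lambda_i$ is the image of $\Phi^{mi}e\Phi^{-mi}\in\mathfrak g$. The commutant of $\mathfrak g$ therefore lies in $\mathcal E$ and consists of scalars. Since $G$ is reductive, $H$ is irreducible.

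As in Lemma 4, $e$ is a scalar plus an element of a single simple ideal $\mathfrak g_1$. Conjugation by $\Phi$ permutes the simple ideals. There are at most $g$ of them and $m=g!$, so $\Phi^m$ preserves $\mathfrak g_1$. Any other simple ideal would commute with every $\Phi^{mi}e\Phi^{-mi}$, and so would lie in $\mathcal E$. This contradicts Step 2.

**Step 4: conclusion.** Suppose $G\ne\mathrm{GSp}(H)$. By Lemma 4, $X_G$ has dimension at most $g$ and degree at most $B$. Let $Y\subset\mathrm{Gr}(g,2r)$ be the Zariski closure of
$$\{\Pi\Lambda':\Lambda'\in X_G,\ \Lambda'\cap\ker\Pi=0\}.$$
In Plücker coordinates this is the image of $X_G$ under a linear projection. So $Y$ obeys the same bounds on dimension and degree. It is $\gamma$-stable because $X_G$ is $\Phi$-stable, and it contains $P_0$.

By (R1), $\overline Y$ is defined over $\mathbf F_4$, obeys the same bounds, and contains $P$. This contradicts (B). ∎

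### Proof of Theorem 1

Multiplication of binary forms is a finite morphism $\mathbf P^n\times\mathbf P^d\to\mathbf P^{2g+2}$. The preimage of $Z$ has dimension at most $n-1$, so its projection to $\mathbf P^n$ is a proper closed subset. Choose a nonzero form over $\mathbf F_2$ vanishing on this subset and on the discriminant locus. Let $\Delta$ be its restriction to monic polynomials.

The given prime above $2$ is induced by an embedding $\overline{\mathbf Q}\to\overline{\mathbf Q}_2$. Extend it to a field isomorphism $\mathbf C\cong\overline{\mathbf Q}_2$. Genericity is invariant under field isomorphisms.

For any $t_1,\dots,t_d$, scale $h=\prod(x-t_i)$ to be integral with $\overline h\ne0$. Then $[fh]$ reduces to $[\overline f\,\overline h]$, which is outside $Z$ because $\Delta(\overline f)\ne0$. Theorem 2 applies. ∎

For the example after Theorem 1, express $\Delta$ in terms of the roots of $f$. It has degree at most $\deg\Delta$ in each root. Substituting $T^{N^i}$ for the $i$-th root therefore gives a nonzero polynomial in $T$. Only finitely many roots of unity of odd order reduce to its zeros.

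### Proof of the Corollary

We may assume $d\ge1$. Since $\dim Z\le2g+1-d$, homogeneous prime avoidance gives $2g+2-d$ forms over $\mathbf F_2$ with no common zero on $Z$. Their integral lifts are Zariski dense among tuples of forms of the same degrees.

By Bertini's theorem, we can choose lifts cutting out a smooth geometrically irreducible $d$-fold over $\mathbf Q$ that meets the squarefree locus and maps generically finitely to moduli. All its $\overline{\mathbf Q}_2$-points reduce outside $Z$. Restrict to the open subset of squarefree polynomials of degree $2g+2$, normalized to be monic, and apply Theorem 2 using $\mathbf C\cong\overline{\mathbf Q}_2$. ∎

## 6. Proof of Theorem 3

Here we apply the same finiteness principle to Hodge–Tate periods. Fix a prime $p$. Put $k=\overline{\mathbf F}_p$ and $\nu=g(g+1)/2$, and let $\mathrm{LG}$ be the Lagrangian Grassmannian of $\mathbf Z_p^{2g}$. We use the following result of Scholze.

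> For a suitable level, the minimal compactification $X$ of the Siegel modular variety over $\mathbf C_p$ has a flat projective model $\mathfrak X$ over $\mathcal O_{\mathbf C_p}$ on which the Hodge line bundle extends to an ample line bundle. There is a finite morphism $\rho:\mathfrak X_k\to\mathrm{LG}_k$ with the following property. For a non-boundary point $J$, and a symplectic basis of $T_pJ$ compatible with its level structure, $\rho$ sends the reduction of the point to the reduction of the Hodge–Tate subspace of $T_pJ\otimes\mathbf C_p$.

This is [Sch, Thm. 4.1.1], with the models constructed in Lemma 2.1.1 and the proof of Theorem 4.3.1 there; see also [PS, §1]. The model is glued from the affinoid preimages of the standard charts of $\mathrm{LG}$. Thus $\rho$ is affine and proper, hence finite.

Let $G$ range over all connected reductive proper subgroups of $\mathrm{GSp}_{2g}$ defined over $\mathbf Q_p$. By Lemma 4 and (R1), each reduction $\overline{X_G}$ is defined over $\mathbf F_p$, has degree at most $B$, and has dimension at most $\nu-g+1$. By (R2), **only finitely many sets $\overline{X_G}$ occur**. Their union $Z'$ is therefore closed, of dimension at most $\nu-g+1$.

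Suppose $J$ is a non-generic $\overline{\mathbf Q}_p$-point. Let $G$ be its connected $p$-adic monodromy group over a finitely generated field of definition. It is reductive and proper. The Hodge–Tate decomposition is given by a cocharacter of $G_{\mathbf C_p}$ [Se], so the Hodge–Tate subspace lies in $X_G(\mathbf C_p)$. Hence $J$ reduces into $\rho^{-1}(Z')$.

Let $\Sigma\subset\mathfrak X_k$ be the union of $\rho^{-1}(Z')$ and the reduction of the boundary. The boundary has dimension $\nu-g$ and $\rho$ is finite, so $\dim\Sigma\le\nu-g+1$.

Choose $\nu-g+2$ sections of a high power of the ample line bundle on $\mathfrak X$ with no common zero on $\Sigma$. On the generic fibre they are Siegel modular forms. Since $\overline{\mathbf Q}$ is dense in $\mathbf C_p$, we can replace them by forms defined over $\overline{\mathbf Q}$ without changing their reductions.

Their common zero locus in $X$ is projective, is defined over $\overline{\mathbf Q}$, and has dimension at least $g-2$. None of its points reduces into $\Sigma$. It therefore misses the boundary, and all its $\overline{\mathbf Q}_p$-points are generic. An isomorphism $\mathbf C\cong\overline{\mathbf Q}_p$ over $\overline{\mathbf Q}$ gives the same conclusion for its complex points.

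Choose an irreducible closed subvariety of dimension $g-2$ over $\overline{\mathbf Q}$ in this locus. Its image in $\mathcal A_g$ has the required properties. ∎
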